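\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\del{\partial}
\newcommand\underdel{\underline\partial}
\newcommand\eps{\epsilon}
\newcommand\RR{\mathbb R}
\newcommand\Sph{\mathbb S^2}
\newcommand\Dcal{\mathcal D}
\newcommand\Ecal{\mathcal E}
\newcommand\Hcal{\mathcal H}
\newcommand\Kcal{\mathcal K}
\newcommand\Ncal{\mathcal N}
\newcommand\Qcal{\mathcal Q}
\newcommand\Tcal{\mathcal T}
\newcommand\omh{\widehat\omega}
\newcommand\mbar{\overline m}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{\bf The critical mass for quadratic Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

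\begin{abstract}
In three space dimensions, small solutions of quadratic Klein-Gordon equations are global, whereas those of the corresponding wave equations may blow up. We determine how much mass is needed to prevent blow-up. For scalar quasilinear equations with data of size $\eps$, the critical mass is $\exp(-(\tau_*+o(1))/(2\eps))$, where $\tau_*$ is the John-H\"ormander constant. No symmetry or genericity of the data is assumed. The existence result extends to symmetric systems with independent masses in $[0,1]$. Their zero mass limit is governed by an asymptotic system from which the components drop out one after another.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Model problem and main results}

We study in $\RR^{1+3}$ the system
\begin{equation}\label{eq:model}
-\Box u_i+m_i^2u_i=F_i:=\sum_jh_{ij}^{\alpha\beta}(Du)\,\del_\alpha\del_\beta u_j+f_i(Du),
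\qquad i=1,\dots,n,
\end{equation}
where $\Box=-\del_t^2+\Delta$, the masses $m_i\in[0,1]$ are independent parameters, and
$$
Du:=(\del_\alpha u_j,\ m_ju_j)_{\alpha,j}.
$$
Greek indices run from $0$ to $3$ and the indices $a,b$ from $1$ to $3$; both are summed when repeated. The functions $h,f$ are smooth and satisfy
$$
h(0)=0,\qquad f(0)=0,\qquad df(0)=0,\qquad h_{ij}^{\alpha\beta}=h_{ji}^{\alpha\beta}=h_{ij}^{\beta\alpha}.
$$
The data are
\begin{equation}\label{eq:data}
(u,\del_tu)(2,\cdot)=\eps\,(u^{(0)},u^{(1)}),\qquad u^{(0)},u^{(1)}\in C_c^\infty(B(0,1)),
\end{equation}
and $T(\eps,m)\le\infty$ denotes the lifespan of the smooth solution.

The zero mass problem, proposed by LeFloch and studied by Dong \cite{Dong1,Dong2}, asks what happens to small solutions as a mass tends to zero. Those papers treat nonlinearities for which the smallness of $\eps$ can be chosen independently of the mass, and \cite{Dong1} leaves the effect of more general quadratic terms open. In general no such uniform result can hold. The problem is then to find the pairs $(\eps,m)$ for which the solution is global.

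Write the quadratic terms of $F_i$ which contain no factor $m_ju_j$ as $\sum_{j,k}Q_{ijk}(u_j,u_k)$, with
$$
Q_{ijk}(\phi,\psi)=h_{ijk}^{\alpha\beta\gamma}\,\del_\alpha\del_\beta\phi\,\del_\gamma\psi+f_{ijk}^{\alpha\beta}\,\del_\alpha\phi\,\del_\beta\psi,
\qquad f_{ijk}^{\alpha\beta}=f_{ikj}^{\beta\alpha}.
$$
For $\omega\in\Sph$ let $\omh=(1,-\omega)$ and
$$
A_{ijk}(\omega)=h_{ijk}^{\alpha\beta\gamma}\omh_\alpha\omh_\beta\omh_\gamma,
\qquad
B_{ijk}(\omega)=f_{ijk}^{\alpha\beta}\omh_\alpha\omh_\beta .
$$
We call $(i,j,k)$ a \emph{null triple} if $A_{ijk}\equiv B_{ijk}\equiv0$. Let $u^{\rm lin}$ solve $\Box u^{\rm lin}=0$ with data $(u^{(0)},u^{(1)})$. Its Friedlander radiation field
$$
U^0(q,\omega):=\lim_{r\to\infty}r\,u^{\rm lin}(r+q,r\omega)
$$
is smooth, is supported in $1\le q\le3$, and vanishes identically only for zero data. The limit holds locally uniformly with all derivatives in $(q,\omega)$; see \cite[Chapter VI]{Hormander}.

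For a single equation we drop the indices $i,j,k$. If $B\equiv0$, the John-H\"ormander constant is
\begin{equation}\label{eq:taustar}
\tau_*:=\Big(\max_{q,\omega}\tfrac12A(\omega)\,\del_q^2U^0(q,\omega)\Big)^{-1}.
\end{equation}
It is finite when $A\not\equiv0$ and the data are nonzero. Indeed, $A$ is then nonzero on a dense set, and $\del_q^2U^0(\cdot,\omega)$ takes both signs unless it vanishes identically.

\begin{theorem}[The critical mass]\label{thm:main}
Let $n=1$, $A\not\equiv0$, $B\equiv0$, and fix $(u^{(0)},u^{(1)})\neq0$. For every $\eta\in(0,\tau_*)$ there are $\eps_0,C>0$ such that the following holds for $0<\eps<\eps_0$.
\begin{itemize}
\item[(i)] If $e^{-(\tau_*-\eta)/(2\eps)}\le m\le1$, then $T(\eps,m)=\infty$ and
$$
|\del u(t,x)|+m|u(t,x)|\le\frac{C\eps}{t+mt^{3/2}} .
$$
\item[(ii)] If $0\le m\le e^{-(\tau_*+\eta)/(2\eps)}$, then $T(\eps,m)<\infty$ and
$$
|\eps\log T(\eps,m)-\tau_*|\le\eta .
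$$
\end{itemize}
\end{theorem}

Thus a mass below the threshold does not delay the blow-up to leading order, and a mass above it removes the blow-up altogether.

Part (i) follows from a result for all systems \eqref{eq:model}. Define the \emph{effective mass}
$$
\mbar:=\min\big\{\max(m_i,m_j,m_k):(i,j,k)\text{ is not null}\big\},
$$
with $\mbar=1$ if all triples are null. Given $\sigma\in[0,\infty]^n$, let $\chi_i(\tau)$ be the indicator function of $[0,\sigma_i)$, and consider the \emph{truncated asymptotic system} for $V=V(\tau,q,\omega)$,
\begin{equation}\label{eq:asym}
2\del_\tau V_i=\sum_{j,k}\chi_i\chi_j\chi_k\big(A_{ijk}V_k\,\del_qV_j+B_{ijk}V_jV_k\big),
\qquad V|_{\tau=0}=\del_qU^0 .
\end{equation}
This system is symmetric hyperbolic because $A_{ijk}=A_{jik}$, and it is solved successively between the times $\sigma_i$. Let $\tau_*(\sigma)\in(0,\infty]$ be the lifespan of the solution all of whose $(q,\omega)$-derivatives are continuous. Since $|\del_\tau V|\le C|V|$ locally, this solution is supported in $1\le q\le3$.

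\begin{theorem}[Systems with independent masses]\label{thm:system}
\ \begin{itemize}
\item[(a)] There are $c,C>0$, depending only on $h,f$, such that if $\|u^{(0)}\|_{H^{12}}+\|u^{(1)}\|_{H^{11}}\le1$ and $\eps\log(e/\mbar)\le c$, then the solution is global and
\begin{equation}\label{eq:unified}
|\del u_i(t,x)|+m_i|u_i(t,x)|\le\frac{C\eps}{t+m_it^{3/2}},\qquad i=1,\dots,n.
\end{equation}
\item[(b)] Fix $u^{(0)},u^{(1)}$ and a sequence of parameters $(\eps,m)$ along which
\begin{equation}\label{eq:regime}
\eps\to0,\qquad 2\eps\log(1/m_i)\to\sigma_i\in[0,\infty].
\end{equation}
Then $\liminf\eps\log T(\eps,m)\ge\tau_*(\sigma)$, and
\begin{equation}\label{eq:limit}
\eps^{-1}r\,\del_tu_i(r+q,r\omega)\big|_{r=e^{\tau/\eps}}\longrightarrow\chi_i(\tau)V_i(\tau,q,\omega)
\end{equation}
locally uniformly for $\tau\in(0,\tau_*(\sigma))\setminus\{\sigma_1,\dots,\sigma_n\}$, $q\ge0$, $\omega\in\Sph$.
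\item[(c)] If in (b) we have $\tau_*(\sigma)=\infty$ and $\eps\log(1/\mbar)$ stays bounded, then for all but finitely many terms of the sequence the solution is global, and \eqref{eq:unified} holds with a common constant.
\end{itemize}
\end{theorem}

We do not decide the borderline case $2\eps\log(1/m)\to\tau_*$, and we prove no blow-up for general systems or for $B\not\equiv0$. An undifferentiated field enters the nonlinearity and the estimate \eqref{eq:unified} only with its mass as a factor.

\subsection*{Previous work and new ideas}

For a fixed positive mass, Klainerman \cite{Klainerman85} and Shatah \cite{Shatah} proved global existence for $\eps\le\eps_0(m)$. For $m=0$, Klainerman \cite{Klainerman86} and Christodoulou \cite{Christodoulou86} proved it under the null condition. Coupled wave and Klein-Gordon systems with fixed masses were treated by Katayama \cite{Katayama} and LeFloch-Ma \cite{LM}, among others. Dong obtained existence and decay uniformly in the mass, for a wave-Klein-Gordon model in \cite{Dong1} and for semilinear null forms in \cite{Dong2}.

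When $m=0$ and the null condition fails, John \cite{John81} gave examples of blow-up. The bound $\liminf\eps\log T\ge\tau_*$ is due to John \cite{John87} and H\"ormander \cite{Hormander87}. The asymptotic equation was introduced in \cite{Hormander87}; see Lindblad-Rodnianski \cite{LR} for systems. Alinhac \cite{Alinhac} showed that the bound is sharp under a nondegeneracy condition on the data. Christodoulou \cite{Christodoulou07} and Speck \cite{Speck} gave a detailed theory of shock formation, and \cite{HKSW,Speck} outline how it applies to all nontrivial profiles. We claim no novelty for the case $m=0$. To our knowledge, the transition between this regime and that of Klainerman and Shatah had not been located.

For existence we use the hyperboloids $t^2-r^2=s^2$, following \cite{Klainerman85,Hormander,LM}. Our first observation is that every quadratic interaction changes the energy at a relative rate of at most $\eps s^{-1}(1+\mbar s)^{-1/2}$, at the cost of two derivatives. It suffices for this that one of the three fields involved, including the one being estimated, has mass at least $\mbar$. The nonlinearity therefore stops acting at $s\approx1/\mbar$, which near the light cone means $t\approx\mbar^{-2}$. To reach that hyperboloid with the sharp constant, we combine an energy estimate which is linear in the highest norm with a compactness argument near the cone. No description is needed of the layers $t\approx m_i^{-2}$, in which $u_i$ changes from wave to Klein-Gordon behaviour.

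For blow-up we apply to the full equation the contact transformation which solves the asymptotic equation, a variant of the classical partial Legendre transform. This gives one fully nonlinear equation which stays regular as the characteristics cross. The idea of unfolding the singularity, and the coercive term produced by the decrease of the Jacobian, come from Alinhac \cite{Alinhac} and Christodoulou \cite{Christodoulou07}. In our variables there is no eikonal equation to solve and no loss of derivatives.

\subsection*{Some special cases}

\paragraph{Null conditions.} If all triples are null, then $\mbar=1$. Theorem \ref{thm:system}(a) then gives global existence for quasilinear systems, uniformly in $m\in[0,1]^n$. For a field $u$ of mass $m$ coupled to a field $v$ of mass $1$, as in \cite{Dong1}, all quadratic terms in $(\del u,v,\del v)$ are allowed. Only the terms $\del u\,\del u$ in the equation for $u$ can impose a relation between $\eps$ and $m$.

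\paragraph{The electron Euler-Poisson system.} Consider, with plasma frequency $m\in[0,1]$,
\begin{equation}\label{eq:EP}
\del_t\varrho+\dive(\varrho v)=0,\qquad
\varrho(\del_tv+v\cdot\nabla v)+\nabla\Pi(\varrho)=m^2\varrho E,\qquad
\dive E=\varrho-1,
\end{equation}
where $E$ is a gradient and the smooth pressure law satisfies $\Pi'(1)=1$, $\Pi''(1)\ne-2$. For fixed $m>0$, Guo \cite{Guo} proved that small neutral irrotational flows are global. For $m=0$ one has the Euler equations, whose small solutions can break down \cite{Sideris}. We take spherically symmetric data $E=\eps u^{(0)}$, $\varrho v=-\eps u^{(1)}$, where $u^{(0)},u^{(1)}\in C_c^\infty(B(0,1))$ are radial vector fields, not both zero. Their radiation field has the form $U^0(q)\,\omega$.

\begin{corollary}\label{cor:EP}
Define $\tau_*$ by \eqref{eq:taustar} with $A=-2-\Pi''(1)$. Then both conclusions of Theorem \ref{thm:main} hold, with $u=E$, for the spherically symmetric solution of \eqref{eq:EP}.
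\end{corollary}

\subsection*{Organisation of the paper}

Section \ref{sec:pre} fixes the notation. Section \ref{sec:energy} contains the energy estimates, and Section \ref{sec:asym} justifies \eqref{eq:asym}. Blow-up is established in Section \ref{sec:blowup}. The main results are deduced in Section \ref{sec:proof}.

\section{Notations and preliminaries}\label{sec:pre}

Implicit constants never depend on $\eps$ or on the masses.

\subsection{The hyperboloidal foliation}

Let $r=|x|$ and $s=\sqrt{t^2-r^2}$. The solution is supported in $\Kcal=\{r\le t-1\}$, where
$$
s\le t\le t(t-r)\le s^2 .
$$
The level sets of $s$ are denoted by $\Hcal_s$, and integrals over them are taken with respect to $dx$. Set
$$
L_a=x^a\del_t+t\del_a,\qquad \Omega_{ab}=x^a\del_b-x^b\del_a,\qquad \underdel_a=t^{-1}L_a .
$$
The fields $\Gamma\in\{\del_\alpha,L_a,\Omega_{ab}\}$ commute with $-\Box+m_i^2$, and $[\Gamma,\del_\alpha]$ is a constant combination of the $\del_\beta$. We define
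$$
|Du|_k=\sum_{|I|\le k}|D\Gamma^Iu|,\qquad
e_k^2=\sum_{i,\,|I|\le k}\Big(\big|\tfrac st\del_t\Gamma^Iu_i\big|^2+\sum_a|\underdel_a\Gamma^Iu_i|^2+m_i^2|\Gamma^Iu_i|^2\Big),
$$
and $\Ecal_k(s)=\|e_k\|_{L^2(\Hcal_s)}$. Then $|Du|_k\lesssim(t/s)e_k$. Since $dt\,dx=(s/t)\,ds\,dx$, the energy identity reads
\begin{equation}\label{eq:identity}
\frac d{ds}\Ecal_k(s)^2=2\sum_{i,\,|I|\le k}\int_{\Hcal_s}\frac st\,\del_t\Gamma^Iu_i\;\Gamma^IF_i\,dx .
\end{equation}

\subsection{Useful inequalities and local theory}

Functions supported in $\Kcal$ obey the Sobolev inequality \cite{Hormander,LM}
$$
\sup_{\Hcal_s}t^{3/2}|\phi|\lesssim\sum_{|J|\le2}\|L^J\phi\|_{L^2(\Hcal_s)} .
$$
As $|L^J(s/t)|\lesssim s/t$, $|L^J(x^a/t)|\lesssim1$ and $[L_b,\underdel_a]=-(x^a/t)\underdel_b$, it gives
\begin{equation}\label{eq:sobolev}
e_k\lesssim t^{-3/2}\Ecal_{k+2}(s),\qquad
t\,|Du|_k\lesssim\frac{t^{1/2}}s\,\Ecal_{k+2}(s)\le(t-r)^{-1/2}\Ecal_{k+2}(s).
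\end{equation}
In particular, a global bound $\Ecal_3\lesssim\eps$ implies \eqref{eq:unified}.

We use the standard local theory \cite{Hormander,LM} in the following form. For small $\eps$ the solution exists for $2\le t\le3$, and $\Ecal_N(2)\lesssim\eps$ with a constant depending on the $H^{N+2}\times H^{N+1}$ norm of $(u^{(0)},u^{(1)})$. For $N\ge10$, it continues smoothly in $s$ as long as $\Ecal_N$ is bounded and $\Ecal_{N-2}$ is below a small constant. Any smooth solution with the same data coincides with this one where both are defined.

\subsection{Coordinates near the light cone}

Put
$$
\tau=\eps\log r,\qquad q=t-r,\qquad\omega=x/r,\qquad u=\eps r^{-1}U .
$$
In the coordinates $(\tau,q,\omega)$ we have $\del_q=\del_t$. Let $Z_1,Z_2,Z_3$ be the rotations, and let
$$
Z_0=\eps\del_\tau=\omega^aL_a-q\,\omega^a\del_a
$$
be the derivative in $\log r$. Conversely,
\begin{equation}\label{eq:frames}
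\del_a=-\omega_a\del_q+r^{-1}(\omega_aZ_0+\omega^b\Omega_{ba}),\qquad
L_a=-q\omega_a\del_q+(1+q/r)(\omega_aZ_0+\omega^b\Omega_{ba}).
\end{equation}
Let $\{\cdots\}$ stand for a linear combination with coefficients smooth in $\omega$. A direct computation gives
\begin{equation}\label{eq:bondi}
\aligned
\eps^{-1}r^2(-\Box+m_i^2)u_i&=2Z_0\del_qU_i-r^{-1}\Big(\sum_\alpha Z_\alpha^2-Z_0\Big)U_i+m_i^2rU_i,\\
\eps^{-1}r\,\del_\alpha u&=\omh_\alpha U_q+r^{-1}\{U,ZU\},\\
\eps^{-1}r\,\del_\alpha\del_\beta u&=\omh_\alpha\omh_\beta U_{qq}+r^{-1}\{U_q,ZU_q\}+r^{-2}\{U,ZU,ZZU\}.
\endaligned
\end{equation}

\section{Energy estimates with the effective mass}\label{sec:energy}

\subsection{The highest order}

Let $N\ge10$ be even and $K=N/2+1$, so that $K+2\le N-2$. By \eqref{eq:sobolev},
\begin{equation}\label{eq:Lambda}
\Lambda(s):=\sup_{\Hcal_s}t\,|Du|_K\lesssim\Ecal_{N-2}(s).
\end{equation}

\begin{proposition}\label{prop:top}
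There are $c_0,C>0$, depending on $N$, such that if $\Ecal_{N-2}\le c_0$ on $[s_0,s]$, then
$$
\Ecal_N(s)\le C\,\Ecal_N(s_0)\exp\Big(C\int_{s_0}^s\Lambda(s')\,\frac{ds'}{s'}\Big).
$$
\end{proposition}

\begin{proof}
For $|I|\le N$ the function $\phi=\Gamma^Iu$ satisfies
$$
\Big|-\Box\phi_i+m_i^2\phi_i-\sum_jh_{ij}^{\alpha\beta}\del_\alpha\del_\beta\phi_j\Big|\lesssim|Du|_K|Du|_N .
$$
We multiply by $2\del_t\phi_i$ and sum. By the symmetry of $h$, with summation over $i,j$,
$$
2h_{ij}^{\alpha\beta}\del_t\phi_i\,\del_\alpha\del_\beta\phi_j
=\del_\alpha\big(2h_{ij}^{\alpha\beta}\del_t\phi_i\,\del_\beta\phi_j\big)-\del_t\big(h_{ij}^{\alpha\beta}\del_\alpha\phi_i\,\del_\beta\phi_j\big)+O\big(|Du|_1|\del\phi|^2\big).
$$
The two divergences change the energy density on $\Hcal_s$ by at most
$$
C|Du|(t/s)^2e_N^2\lesssim t^{3/2}s^{-3}\Ecal_2\,e_N^2\le c_0e_N^2 .
$$
For small $c_0$ we thus obtain an energy $\widetilde\Ecal^2$, comparable to $\Ecal_N^2$, such that
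$$
\frac d{ds}\widetilde\Ecal^2\lesssim\int_{\Hcal_s}\frac st|Du|_K|Du|_N^2\,dx\lesssim\frac{\Lambda(s)}s\,\widetilde\Ecal^2 .
$$
Gronwall's inequality concludes the proof.
\end{proof}

\subsection{The gain at lower order}

\begin{proposition}\label{prop:low}
If $\Ecal_8(s)\le c_0$, then
$$
\frac d{ds}\Ecal_8(s)^2\lesssim\frac{\Ecal_{10}(s)^3}{s(1+\mbar s)^{1/2}} .
$$
\end{proposition}

\begin{proof}
We bound the integrand of \eqref{eq:identity} for $|I|\le8$. Each term of $\Gamma^IF_i$ is a bounded function times a product of factors $D\Gamma^Ju$ whose orders $|J|$ add up to at most $9$. Recall that $e_6\lesssim t^{-3/2}\Ecal_8$.

\emph{Terms of degree at least three} contribute at most $C(t/s)^3e_6^2e_{10}^2\lesssim s^{-3}\Ecal_8e_{10}^2$.

\emph{Quadratic terms with a factor $m_j\Gamma^Ju_j$.} This factor is at most $e_{|J|}$. The contribution is therefore bounded by
\begin{equation}\label{eq:good}
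C(t/s)\,e_6e_{10}^2\lesssim s^{-3/2}\Ecal_8e_{10}^2 .
\end{equation}

\emph{Null triples.} Here $\Gamma^IQ_{ijk}(u_j,u_k)$ is a sum of terms $Q(\Gamma^Ju_j,\Gamma^{J'}u_k)$ with $|J|+|J'|\le8$, where each $Q$ again satisfies the null condition \cite{Klainerman86,Hormander}. Substitute $\del_a=\underdel_a-(x^a/t)\del_t$. The coefficients of the terms containing only $\del_t$ are the symbols of $Q$ evaluated at $(1,-x/t)$. They vanish for $r=t$, so they are $O(1-r/t)=O(s^2/t^2)$. Every other term has a factor of the form $\underdel_a\Gamma^{J''}u$. Hence $|Q|\lesssim(t/s)e_6e_{10}$, and we obtain \eqref{eq:good} again.

\emph{Triples which are not null.} The integrand is $s/t$ times a product of three factors $\del\Gamma^Ju_l$, with $l=i,j,k$. For one of them $m_l\ge\mbar$. Using the mass term of the energy, that factor satisfies
$$
|\del\Gamma^Ju_l|\lesssim\min(t/s,\,1/\mbar)\,e_{|J|+1}.
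$$
The contribution is thus at most $C(t/s)\min(t/s,1/\mbar)\,t^{-3/2}\,\Ecal_8e_{10}^2$. Bounding the minimum by its first entry, and then by the geometric mean, we get
$$
(t/s)\min(t/s,1/\mbar)\,t^{-3/2}\le\min\big(t^{1/2}s^{-2},\ \mbar^{-1/2}s^{-3/2}\big)\lesssim s^{-1}(1+\mbar s)^{-1/2}.
$$
Since $\mbar\le1$, the last expression also dominates $s^{-3/2}$.
\end{proof}

\subsection{Two continuation criteria}

\begin{proposition}\label{prop:criteria}
There is $c_1>0$ with the following property. Suppose that the solution exists up to $\Hcal_{s_1}$, $s_1\ge2$, and that $\Ecal_{10}(s_1)\le\delta\le c_1$.
\begin{itemize}
\item[(i)] If $\delta\log\big(e+(\mbar s_1)^{-1}\big)\le c_1$, the solution is global and $\Ecal_8(s)\le2\delta$ for $s\ge s_1$.
\item[(ii)] In any case, $T(\eps,m)\ge s_1^2$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\ell=\log(e+(\mbar s_1)^{-1})\ge1$. As long as $\Ecal_8\le2\delta$, Proposition \ref{prop:top} and \eqref{eq:Lambda} give $\Ecal_{10}(s)\le C\delta(s/s_1)^{C\delta}$. For $s=s_1e^y$ we have $1+\mbar s\ge\max(1,e^{y-\ell})$. Proposition \ref{prop:low} then yields
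$$
\Ecal_8(s)^2\le\delta^2+C\delta^3\int_0^\infty e^{3C\delta y}\min\big(1,e^{(\ell-y)/2}\big)\,dy\le\delta^2+C'\delta^3\ell\le2\delta^2
$$
if $c_1$ is small. The claim follows by continuity.

(ii) Let $\vartheta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Multiply $h$ and $f$ by $\vartheta(t/s_1^2)$. This does not alter the equation for $t\le s_1^2$, and in particular not in $\Kcal\cap\{s\le s_1\}$. Since $|\Gamma^I\vartheta(t/s_1^2)|\lesssim1$ in $\Kcal$, Proposition \ref{prop:top} holds for the new equation, with the supremum in $\Lambda$ restricted to $t\le2s_1^2$. By \eqref{eq:sobolev}, now $\Lambda(s)\lesssim(s_1/s)\Ecal_{10}(s)$. Therefore
$$
\Ecal_{10}(s)\le C\delta\exp\Big(C\sup_{[s_1,s]}\Ecal_{10}\Big).
$$
For small $\delta$ the new equation thus has a global solution, which solves \eqref{eq:model} for $t\le s_1^2$.
\end{proof}

\section{The zero mass limit near the light cone}\label{sec:asym}

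In this section we fix the data and a sequence satisfying \eqref{eq:regime}. Limits, and the phrase ``for small $\eps$'', refer to this sequence. For an even $N\ge10$ set
$$
s_\tau=2e^{\tau/(2\eps)},\qquad M(\tau)=\limsup\ \eps^{-1}\sup_{2\le s\le s_\tau}\Ecal_N(s).
$$
The supremum is understood to be infinite when the solution does not reach $\Hcal_{s_\tau}$.

\subsection{Convergence under an energy bound}

\begin{lemma}\label{lem:limit}
Let $0<\tau_1<\tau_*(\sigma)$, assume $M(\tau_1)<\infty$, and put $\Sigma=(0,\tau_1)\setminus\{\sigma_1,\dots,\sigma_n\}$. Then \eqref{eq:limit} holds locally uniformly for $\tau\in\Sigma$. Moreover, for every compact interval $S\subset\Sigma$,
\begin{equation}\label{eq:Lambdabound}
\limsup\ \eps^{-1}\sup_{\tau\in S}\Lambda(s_\tau)\le C\sup_{\tau\in S}\|V(\tau)\|_{C^K(\RR\times\Sph)},
\end{equation}
where $C$ depends only on $N$ and $n$, and not on $M(\tau_1)$.
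\end{lemma}

\begin{proof}
\emph{Step 1: bounds.} Write $V^\eps=\del_qU=\eps^{-1}r\del_tu$. Fix $R\ge3$ and $\tau_2<\tau_1$, and consider the region
$$
0\le q\le R,\qquad r\ge2R,\qquad\tau\le\tau_2 .
$$
We have $U=0$ for $q\le1$, and in the rest of the region $4\le s^2\le3Rr\le s_{\tau_1}^2$ for small $\eps$. From \eqref{eq:sobolev} and $U=\int_0^qV^\eps$ we obtain, with constants depending on $R$ and $M(\tau_1)$,
\begin{equation}\label{eq:conebounds}
\sum_{l+|J|\le N-2}\big|\del_q^lZ^J(U,V^\eps)\big|\lesssim1,\qquad m_i|U_i|+m_i|V_i^\eps|\lesssim r^{-1/2}.
\end{equation}
Let $\Ncal_i(W)=\sum_{j,k}(A_{ijk}W_k\del_qW_j+B_{ijk}W_jW_k)$. By \eqref{eq:bondi} and \eqref{eq:conebounds},
\begin{equation}\label{eq:approx}
2\del_\tau V_i^\eps=\Ncal_i(V^\eps)+\eps^{-1}O\big(r^{-1/2}+m_i^2r\big).
\end{equation}

\emph{Step 2: the limit.} On compact subsets of $0<\tau<\sigma_i$ the error in \eqref{eq:approx} tends to zero, so $\del_\tau V_i^\eps$ is bounded. On compact subsets of $\tau>\sigma_i$ we have $m_i^2r\to\infty$, so $V_i^\eps\to0$ by \eqref{eq:conebounds}. By the Arzel\`a-Ascoli theorem, each subsequence has a further subsequence along which $V^\eps$ and $\del_qV^\eps$ converge locally uniformly on $\Sigma\times[0,\infty)\times\Sph$. Call the limit $W$. It vanishes for $q\le1$, and $W_i=0$ for $\tau>\sigma_i$. By \eqref{eq:sobolev}, $W$ and $\del_qW$ are bounded independently of $R$.

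Let $0<\tau<\min(\sigma_i,\tau_1)$. Integrating \eqref{eq:approx} from a fixed radius $r_0\ge2R$ gives
$$
V_i^\eps(\tau)=V_i^\eps\big|_{r=r_0}+\frac12\int_{\eps\log r_0}^\tau\Ncal_i(V^\eps)\,d\tau'+O\big(r_0^{-1/2}+m_i^2e^{\tau/\eps}\big).
$$
Here $m_i\to0$. On bounded time intervals $\Box(\eps^{-1}u_i-u_i^{\rm lin})=O(\eps+m_i^2)$ in $H^3$, so $\eps^{-1}u_i\to u_i^{\rm lin}$ in $C^1$ there. We let first $\eps\to0$, using dominated convergence, and then $r_0\to\infty$. The result is
$$
W_i(\tau)=\del_qU_i^0+\frac12\int_0^\tau\Ncal_i(W)\,d\tau'\qquad(\tau<\sigma_i).
$$
The vector $\chi V:=(\chi_iV_i)_i$ satisfies the same relations. Between two consecutive times $\sigma_j$, the components of $W$ and of $\chi V$ with $\chi_i=1$ are therefore bounded Lipschitz solutions of the same symmetric system. For fixed $\omega$, an integration by parts gives
$$
\frac d{d\tau}\int_0^\infty e^{-q}|W-\chi V|^2dq\lesssim\int_0^\infty e^{-q}|W-\chi V|^2dq .
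$$
Hence $W=\chi V$ on each of these intervals in turn. The whole sequence converges, which is \eqref{eq:limit}.

\emph{Step 3: proof of \eqref{eq:Lambdabound}.} On $\Hcal_{s_\tau}\cap\{1\le q\le R\}$ we have $\eps\log r=\tau+o(1)$. For $\eps\log r$ near $S$, regard $V^\eps-\chi V$ as a function of $(\log r,q,\omega)$. It is bounded in $C^{N-2}$ and tends to zero uniformly. By interpolation it tends to zero in $C^K$.

We now use \eqref{eq:frames}, the second line of \eqref{eq:bondi}, and the fact that $V=0$ for $q\ge3$. For $|I|\le K$ and $q\le R$ they give
$$
\eps^{-1}t\,|\Gamma^I\del u|\le C\sup_{\tau\in S}\|V(\tau)\|_{C^K}+o(1),
$$
with $C$ independent of $R$ and $M(\tau_1)$. Also $\eps^{-1}t\,m_i|\Gamma^Iu_i|=O(t^{-1/2})=o(1)$. For $q\ge R$, \eqref{eq:sobolev} gives $\eps^{-1}t|Du|_K\lesssim(M(\tau_1)+1)R^{-1/2}$. Letting $\eps\to0$ and then $R\to\infty$ proves \eqref{eq:Lambdabound}.
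\end{proof}

\subsection{Propagation of the energy bound}

\begin{proposition}\label{prop:bounded}
For every even $N\ge10$ and every $\tau<\tau_*(\sigma)$ we have $M(\tau)<\infty$.
\end{proposition}

\begin{proof}
We know that $M(0)<\infty$. By Proposition \ref{prop:top} and \eqref{eq:Lambda}, for $s_\tau\le s\le s_{\tau'}$,
$$
\Ecal_N(s)\le C\Ecal_N(s_\tau)\exp\Big(C(\tau'-\tau)\,\eps^{-1}\sup_{[s_\tau,s]}\Ecal_N\Big)
$$
as long as $\Ecal_N\le c_0$. A continuity argument gives $c>0$, independent of $\tau$, such that
\begin{equation}\label{eq:open}
M(\tau)<\infty\quad\Longrightarrow\quad M\Big(\tau+\frac c{1+M(\tau)}\Big)<\infty .
\end{equation}
So $\tau^\sharp:=\sup\{\tau:M(\tau)<\infty\}$ is positive.

Suppose that $\tau^\sharp<\tau_*(\sigma)$. Choose $\tau_0\in(0,\tau^\sharp)$ such that $[\tau_0,\tau^\sharp)$ contains no $\sigma_i$. For $\tau_0<\tau<\tau^\sharp$, apply Lemma \ref{lem:limit} with $S=[\tau_0,\tau]$ and any $\tau_1\in(\tau,\tau^\sharp)$. Together with Proposition \ref{prop:top}, it yields
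$$
M(\tau)\le CM(\tau_0)\exp\Big(C\tau^\sharp\sup_{[0,\tau^\sharp]}\|V\|_{C^K}\Big).
$$
The right side does not depend on $\tau$. For $\tau$ close to $\tau^\sharp$, \eqref{eq:open} now contradicts the definition of $\tau^\sharp$.
\end{proof}

\section{Blow-up below the critical mass}\label{sec:blowup}

We now assume the hypotheses of Theorem \ref{thm:main}, and set
$$
\lambda(\tau,\omega)=\tfrac12\tau A(\omega).
$$
For $\tau<\sigma$, \eqref{eq:asym} is the Burgers equation $2V_\tau=AVV_q$. Its solution is
\begin{equation}\label{eq:burgers}
V(\tau,q,\omega)=\del_\xi U^0(\xi,\omega),\qquad q=\xi-\lambda\,\del_\xi U^0(\xi,\omega).
\end{equation}
Hence $\tau_*(\sigma)=\infty$ if $\sigma<\tau_*$, and $\tau_*(\sigma)=\tau_*$ if $\sigma>\tau_*$.

\begin{proposition}\label{prop:blowup}
Along any sequence \eqref{eq:regime} with $\sigma>\tau_*$ we have $\limsup\eps\log T(\eps,m)\le\tau_*$.
\end{proposition}

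We argue by contradiction. After passing to a subsequence, we assume throughout this section that
$$
T(\eps,m)\ge2e^{\tau_1/\eps}\qquad\text{for some }\tau_1\in(\tau_*,\sigma).
$$
Put $\tau_0=\tau_*/2$. Then $U$ is smooth for $\tau_0\le\tau\le\tau_1$ and $0\le q<e^{\tau_1/\eps}$.

\subsection{The equation in slow time}

Consider smooth functions of $(\tau,\omega)\in[\tau_0,\tau_1]\times\Sph$ and of finitely many real variables, depending on $\eps$. We call such a function \emph{moderate} if, on bounded sets, each of its derivatives (including order zero) is $O(\eps^{-C})$ for some $C$. We call it \emph{negligible} if each is $O(\eps^C)$ for every $C$. The functions
$$
\kappa:=(\eps r)^{-1}=\eps^{-1}e^{-\tau/\eps},\qquad\kappa^{1/2},\qquad m,\qquad m^2r
$$
are negligible, the last one because $\tau_1<\sigma$. We claim that
\begin{equation}\label{eq:slow}
2U_{\tau q}-AU_qU_{qq}=\kappa\,g^{\alpha\beta}Z_\alpha Z_\beta U+R_0+\kappa R_1,
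\end{equation}
where, omitting the dependence on $(\tau,\omega)$,
\begin{itemize}
\item $g$ is symmetric and $g^{\alpha\beta}-\delta^{\alpha\beta}$ is a negligible function of $(U,U_q,ZU)$;
\item $R_0(U,U_q,U_{qq})$ is negligible and $R_1(U,U_q,ZU,U_{qq},ZU_q)$ is moderate;
\item $R_0$ and $R_1$ are affine in $(U_{qq},ZU_q)$.
\end{itemize}

To see this, multiply \eqref{eq:model} by $r^2/\eps^2$ and use \eqref{eq:bondi}. We have $Du=\eps z/r$, with $z=z_0+r^{-1}\{U,ZU\}$ and $z_0=(\omh U_q,mU)$. The functions $(r/\eps)h(\eps z/r)$ and $(r/\eps)^2f(\eps z/r)$ differ negligibly from their linear and quadratic Taylor terms, respectively. Replacing $z$ by $z_0$ changes them by $\kappa$ times a moderate function. The nonlinear contribution to the coefficient of $ZZU$ is $r^{-2}$ times a moderate function, and its antisymmetric part produces first order terms. Finally $B\equiv0$, and \eqref{eq:slow} follows.

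\begin{lemma}\label{lem:smooth}
On compact subsets of $[\tau_0,\tau_*)\times[0,\infty)\times\Sph$, we have $U_q\to V$ with all derivatives in $(\tau,q,\omega)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:bounded}, \eqref{eq:conebounds} holds for every $N$. Lemma \ref{lem:limit} and interpolation give the convergence of all $(q,\omega)$-derivatives. Since $\del_\tau=\eps^{-1}Z_0$, every derivative of $U$ is $O(\eps^{-C})$. The right side of \eqref{eq:slow} therefore tends to zero with all its derivatives. The convergence of the $\tau$-derivatives follows from \eqref{eq:slow} by induction on their order.
\end{proof}

The rest of the argument uses only \eqref{eq:slow}, Lemma \ref{lem:smooth}, and the vanishing of $U$ for $q\le1$.

\subsection{A contact transformation}

Where $1+\lambda U_{qq}>0$, we replace $q$ and $U$ by
$$
\xi=q+\lambda U_q,\qquad w(\tau,\xi,\omega)=U+\tfrac12\lambda U_q^2 .
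$$
Derivatives of $U$ are taken in the coordinates $(\tau,q,\omega)$, and those of $w$ in $(\tau,\xi,\omega)$. From $dw-U_q\,d\xi=dU-U_q\,dq-\frac12U_q^2\,d\lambda$ we read off
$$
U_q=w_\xi,\qquad U_\tau=w_\tau+\tfrac14Aw_\xi^2,\qquad Z_\alpha U=Z_\alpha w+\tfrac12(Z_\alpha\lambda)w_\xi^2 .
$$
Thus $q=\xi-\lambda w_\xi$ and $U=w-\frac12\lambda w_\xi^2$, and the Jacobian is
\begin{equation}\label{eq:mu}
\mu:=\frac{\del q}{\del\xi}=1-\lambda w_{\xi\xi}=\frac1{1+\lambda U_{qq}}>0 .
\end{equation}
In the new coordinates $\del_q$ becomes $\mu^{-1}\del_\xi$, and $Z_\alpha$ becomes $Z_\alpha+\mu^{-1}Z_\alpha(\lambda w_\xi)\del_\xi$. Consequently
$$
\mu U_{qq}=w_{\xi\xi},\qquad
\mu Z_\alpha U_q=Z_\alpha w_\xi+(Z_\alpha\lambda)w_\xi w_{\xi\xi},\qquad
\mu\,(2U_{\tau q}-AU_qU_{qq})=2w_{\tau\xi},
$$
and $\mu(Z_\alpha Z_\beta U-Z_\alpha Z_\beta w)$ is a polynomial in $(w_\xi,w_{\xi\xi},Zw_\xi)$ with moderate coefficients. As \eqref{eq:slow} is affine in the second derivatives, multiplication by $\mu$ removes every negative power of $\mu$. We obtain
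\begin{equation}\label{eq:w}
2w_{\tau\xi}-\kappa\mu\,g^{\alpha\beta}Z_\alpha Z_\beta w=\widetilde R_0(w,w_\xi,w_{\xi\xi})+\kappa\widetilde R_1(w,w_\xi,Zw,w_{\xi\xi},Zw_\xi),
\end{equation}
with $\widetilde R_0$ negligible and $\widetilde R_1$ moderate. Here $g^{\alpha\beta}-\delta^{\alpha\beta}$ is a negligible function of $(w,w_\xi,Zw)$.

Linearising \eqref{eq:w} in the second derivatives of $w$, including the one contained in $\mu$, gives the operator
$$
P\phi=2Y\phi_\xi-G^{\alpha\beta}Z_\alpha Z_\beta\phi,\qquad
G^{\alpha\beta}=\kappa\mu\,g^{\alpha\beta},\qquad
Y=\del_\tau+y\,\del_\xi+\kappa\,y^\alpha Z_\alpha .
$$
As functions of the derivatives of $w$ of order at most two, $y$ is negligible and the $y^\alpha$ are moderate.

\subsection{An energy estimate uniform in the Jacobian}

Let $\nu=(\tau_1-\tau_*)/6$, $\varphi=\tau+\nu\xi$ and $p_0=3\tau_*/4$. We work on the domains
$$
\Tcal(p)=\{\tau\ge\tau_0,\ \xi\ge0,\ \varphi\le p\}\times\Sph,\qquad p_0\le p\le\tau_1,
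$$
with the measure $d\tau\,d\xi\,d\omega$. We write $\Dcal$ for any of $\del_\tau,\del_\xi,Z_1,Z_2,Z_3$, and regard $U^0=U^0(\xi,\omega)$ as a function on $\Tcal(p)$. Fix $\eta_1\in(0,1]$ so small that the bound
\begin{equation}\label{eq:boot}
\|w-U^0\|_{C^7(\Tcal(p))}\le\eta_1
\end{equation}
implies $|\lambda w_{\tau\xi\xi}|\le1/(2\tau_1)$.

\begin{lemma}\label{lem:linear}
Suppose that \eqref{eq:boot} holds and that $\mu>0$ on $\Tcal(p)$. For small $\eps$ and every smooth $\phi$ vanishing near $\xi=0$,
$$
\int_{\Tcal(p)}\big(\phi^2+\phi_\xi^2+\kappa|Z\phi|^2\big)\lesssim\int_{\Tcal(p)}|P\phi|^2+\int_{\Tcal(p)\cap\{\tau=\tau_0\}}|\Dcal\phi|^2 .
$$
The constant and the smallness of $\eps$ do not depend on $p$, on $w$, or on $\min\mu$.
\end{lemma}

\begin{proof}
By \eqref{eq:mu} we have $\mu/\tau-\mu_\tau=1/\tau+\lambda w_{\tau\xi\xi}\ge1/(2\tau_1)$. Since $\mu_\xi$ is bounded and $\mu>0$, there is a constant $\theta>0$ such that, for $\eps\le\tau_0$,
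\begin{equation}\label{eq:coercive}
\mu/\eps-\mu_\tau-\theta\mu_\xi\ge\frac1{4\tau_1}.
\end{equation}
Set $X=Y+\theta\del_\xi$, and
$$
G[\phi]=G^{\alpha\beta}Z_\alpha\phi\,Z_\beta\phi\ge0,\qquad\Qcal=(Y\phi)^2+\phi_\xi^2+\kappa|Z\phi|^2 .
$$
We have the two identities
$$
\aligned
2Y\phi_\xi\,X\phi&=\del_\xi\big((Y\phi)^2\big)+\theta\,Y(\phi_\xi^2)+2Y\phi\,[Y,\del_\xi]\phi,\\
-G^{\alpha\beta}Z_\alpha Z_\beta\phi\,X\phi&=-Z_\alpha\big(G^{\alpha\beta}Z_\beta\phi\,X\phi\big)+\tfrac12X\big(G[\phi]\big)-\tfrac12(XG^{\alpha\beta})Z_\alpha\phi\,Z_\beta\phi\\
&\quad+(Z_\alpha G^{\alpha\beta})Z_\beta\phi\,X\phi+G^{\alpha\beta}Z_\beta\phi\,[Z_\alpha,X]\phi .
\endaligned
$$
By the form of $Y$, both $[Y,\del_\xi]\phi$ and $[Z_\alpha,X]\phi$ are $o(1)\Qcal^{1/2}$, and $\dive X=\dive Y=o(1)$. The fields $Z_\alpha$ are divergence free, and $|G|+|ZG|\lesssim\kappa$. Therefore
$$
P\phi\,X\phi=\dive J-\tfrac12(XG^{\alpha\beta})Z_\alpha\phi\,Z_\beta\phi+o(1)\Qcal,
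$$
with the vector field
$$
J=(Y\phi)^2\del_\xi+\theta\phi_\xi^2\,Y+\tfrac12G[\phi]\,X-\big(G^{\alpha\beta}Z_\beta\phi\,X\phi\big)Z_\alpha .
$$
Since $\del_\tau\kappa=-\kappa/\eps$, we have
$$
-XG^{\alpha\beta}=\kappa\big((\mu/\eps-\mu_\tau-\theta\mu_\xi)\delta^{\alpha\beta}+o(1)\big).
$$
By \eqref{eq:coercive}, this matrix is at least $c\kappa$ times the identity.

Next, $Y\varphi=1+o(1)$ and $X\varphi=1+\theta\nu+o(1)$. The Cauchy-Schwarz inequality for $G$ gives $|G^{0\beta}Z_\beta\phi|\le(G^{00})^{1/2}G[\phi]^{1/2}=o(1)G[\phi]^{1/2}$. It follows that
$$
J\varphi\ge c\big((Y\phi)^2+\phi_\xi^2+G[\phi]\big)\ge0 .
$$
Altogether,
$$
e^{-\varphi}P\phi\,X\phi\ge\dive(e^{-\varphi}J)+c\,e^{-\varphi}\Qcal .
$$
We integrate over $\Tcal(p)$. The outgoing flux is nonnegative on $\varphi=p$, vanishes on $\xi=0$, and is $O(|\Dcal\phi|^2)$ on $\tau=\tau_0$. Since $|X\phi|\lesssim\Qcal^{1/2}$, this gives the required bound for $\int\Qcal$. Finally $\int\phi^2\lesssim\int\phi_\xi^2$.
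\end{proof}

\begin{lemma}\label{lem:nonlinear}
Suppose that $w$ is defined on $\Tcal(p)$ and satisfies \eqref{eq:boot}. Then $\|w-U^0\|_{C^7(\Tcal(p))}=o(1)$, uniformly in $p\in[p_0,\tau_1]$.
\end{lemma}

\begin{proof}
By \eqref{eq:burgers}, $1+\lambda V_q=(1-\lambda\del_\xi^2U^0)^{-1}$ has a positive lower bound for $\tau\le p_0$. Lemma \ref{lem:smooth} and the implicit function theorem show that $w$ is defined on $\Tcal(p_0)$ for small $\eps$, and that $w_\xi\to\del_\xi U^0$ there with all derivatives. Since $w=U^0=0$ for $\xi\le1$, we get
\begin{equation}\label{eq:start}
w\to U^0\quad\text{in }C^\infty(\Tcal(p_0)).
\end{equation}

For $|I|\le10$ let $\phi_I=\Dcal^I(w-U^0)$, and define the finite number $H$ by
$$
H^2=\sum_{|I|\le10}\int_{\Tcal(p)}\big(\phi_I^2+(\del_\xi\phi_I)^2+\kappa|Z\phi_I|^2\big).
$$
We have $Pw=o(1)$ by \eqref{eq:w}, and $P\Dcal^IU^0=o(1)$ because $U^0$ does not depend on $\tau$.

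For $1\le|I|\le10$ we apply $\Dcal^I$ to \eqref{eq:w}. Note that $[\Dcal,Z_\alpha]$ is a constant combination of the $Z_\beta$. The terms with $|I|+2$ derivatives of $w$ form $P\Dcal^Iw$. In each remaining term, all factors but one have order at most $7$ and are bounded by \eqref{eq:boot}. For the last factor there are two cases.
\begin{itemize}
\item It comes from one of the arguments $w,w_\xi,w_{\xi\xi}$. Then it is bounded by $\sum_{|I'|\le10}(|\Dcal^{I'}w|+|\del_\xi\Dcal^{I'}w|)$, and its coefficient is negligible.
\item It comes from one of the arguments $Zw,Zw_\xi,ZZw$. Then it is bounded by $C\sum_{|I'|\le10}|Z\Dcal^{I'}w|$, and its coefficient is $\kappa$ times a moderate function, hence $o(1)\kappa^{1/2}$.
\end{itemize}
Terms in which no derivative falls on an argument are $o(1)$. It follows that $\|P\phi_I\|_{L^2(\Tcal(p))}\le o(1)(1+H)$.

The boundary terms on $\tau=\tau_0$ are $o(1)$ as well, because the proof of \eqref{eq:start} applies on any bounded range of $\xi$ when $\tau\le p_0$. Lemma \ref{lem:linear} now gives $H\le o(1)(1+H)$, so $H=o(1)$. The four-dimensional domains $\Tcal(p)$ are products of $\Sph$ with similar triangles of comparable sizes. Hence $H^{10}\subset C^7$ on them with a uniform constant, and the lemma follows.
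\end{proof}

\subsection{Proof of Proposition \ref{prop:blowup}}

The inverse change of variables is obtained by solving
\begin{equation}\label{eq:ode}
\del_\xi q=\big(1+\lambda U_{qq}(\tau,q,\omega)\big)^{-1},\qquad q|_{\xi=0}=0,
\end{equation}
inside the relatively open set $\mathcal O$ where $q<e^{\tau_1/\eps}$ and $1+\lambda U_{qq}>0$. Fix a small $\eps$. Call $p\in[p_0,\tau_1]$ admissible if \eqref{eq:ode} is solvable on $\Tcal(p)$ and \eqref{eq:boot} holds. By \eqref{eq:start}, $p_0$ is admissible.

For admissible $p$, \eqref{eq:mu} and \eqref{eq:boot} give $0<\mu\le C$. Hence $0\le q\le C$ and $1+\lambda U_{qq}\ge1/C$, so the solutions of \eqref{eq:ode} stay in a fixed compact subset of $\mathcal O$. They can therefore be continued in $\xi$ by an amount independent of $p$. This shows that the set of admissible $p$ is closed. Together with Lemma \ref{lem:nonlinear}, which improves \eqref{eq:boot}, it also shows that this set is open in $[p_0,\tau_1]$.

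So $\tau_1$ is admissible, and Lemma \ref{lem:nonlinear} gives
$$
0<\mu=1-\tfrac12\tau A(\omega)\,\del_\xi^2U^0(\xi,\omega)+o(1)\qquad\text{on }\Tcal(\tau_1).
$$
Take $(\xi,\omega)$ at which the maximum in \eqref{eq:taustar} is attained, and $\tau=(\tau_*+\tau_1)/2$. This point lies in $\Tcal(\tau_1)$ because $\xi\le3$. There the right side tends to $1-\tau/\tau_*<0$, a contradiction. \qed

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:system}]
For (a), apply Proposition \ref{prop:criteria}(i) with $s_1=2$ and $\delta=C\eps$, and then use \eqref{eq:sobolev}.

For (b), let $\tau<\tau_*(\sigma)$. Proposition \ref{prop:bounded} gives $\Ecal_{10}\le C\eps$ on $[2,s_\tau]$ for small $\eps$. Hence $T(\eps,m)\ge s_\tau^2\ge e^{\tau/\eps}$ by Proposition \ref{prop:criteria}(ii), and \eqref{eq:limit} follows from Lemma \ref{lem:limit}.

For (c), choose a finite $\tau>\limsup2\eps\log(1/\mbar)$. Again $\Ecal_{10}\le C\eps$ on $[2,s_\tau]$, and now $\mbar s_\tau\to\infty$. Proposition \ref{prop:criteria}(i) therefore applies with $s_1=s_\tau$ for small $\eps$. The solution is global and $\Ecal_8\le2C\eps$ for all $s$, which implies \eqref{eq:unified}.
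\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $\mbar=m$. If (i) failed, there would be a sequence in the range of (i), with $\eps\to0$, along which the solution is not global or the best constant $C$ tends to infinity. A subsequence satisfies \eqref{eq:regime} with $\sigma\le\tau_*-\eta$. Then $\tau_*(\sigma)=\infty$, which contradicts Theorem \ref{thm:system}(c).

Any sequence in the range of (ii) with $\eps\to0$ has a subsequence satisfying \eqref{eq:regime} with $\sigma\ge\tau_*+\eta$. Along it, Theorem \ref{thm:system}(b) and Proposition \ref{prop:blowup} give $\eps\log T\to\tau_*$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:EP}]
A smooth radial vector field is curl free and is determined by its divergence. In spherical symmetry, \eqref{eq:EP} is therefore equivalent to $\varrho=1+\dive E$, $v=-\del_tE/\varrho$ and
$$
-\Box E^a+m^2E^a=\big(\Pi'(\varrho)-1-|v|^2\big)\Delta E^a-v^a\del_t\del_bE^b-v^b\del_t\del_aE^b-m\,(mE^a)\dive E .
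$$
This system is $O(3)$-equivariant, so it preserves radial fields. It has the symmetric form \eqref{eq:model} near $DE=0$, which is all that the proofs use, except for the extra factor $m\le1$ in the last term. That factor is harmless, because terms containing $m_ju_j$ were treated as errors throughout.

We have $\mbar=m$, and for $\tau<\sigma$ the asymptotic system is
$$
2\del_\tau V=-\Pi''(1)(\omega\cdot V)\del_qV-(\omega\cdot\del_qV)V-(V\cdot\del_qV)\omega .
$$
Its solution is $\omega$ times the solution \eqref{eq:burgers} with $A=-2-\Pi''(1)$. This gives (i), and the lower bound in (ii), as before.

Finally, write $E=\psi(t,r)\omega$, so that $\varrho=1+\psi_r+2\psi/r$. The equation becomes
$$
-\Box\psi+\frac{2\psi}{r^2}+m^2\psi=\Big(\Pi'(\varrho)-1-\frac{\psi_t^2}{\varrho^2}\Big)\Big(\Delta\psi-\frac{2\psi}{r^2}\Big)+\frac{2\psi_t}\varrho\Big(\psi_{tr}+\frac{\psi_t}r\Big)-m^2\psi(\varrho-1).
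$$
For $U=r\psi/\eps$ this is of the form \eqref{eq:slow} with the same $A$, the terms with explicit negative powers of $r$ being absorbed in $\kappa R_1$. Lemma \ref{lem:smooth} holds with the same proof. So the argument of Section \ref{sec:blowup} applies, and gives the upper bound in (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alinhac} S. Alinhac, Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II, Acta Math. 182 (1999), 1--23.

\bibitem{Christodoulou86} D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, Comm. Pure Appl. Math. 39 (1986), 267--282.

\bibitem{Christodoulou07} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, 2007.

\bibitem{Dong1} S. Dong, The zero mass problem for Klein-Gordon equations, arXiv preprint, May 2019.

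\bibitem{Dong2} S. Dong, The zero mass problem for Klein-Gordon equations: quadratic null interactions, Forum Math. Sigma 10 (2022); arXiv:2004.10467.

\bibitem{Guo} Y. Guo, Smooth irrotational flows in the large to the Euler-Poisson system in $\RR^{3+1}$, Comm. Math. Phys. 195 (1998), 249--265.

\bibitem{HKSW} G. Holzegel, S. Klainerman, J. Speck and W. Wong, Shock formation in small-data solutions to 3D quasilinear wave equations: an overview, arXiv:1407.6276.

\bibitem{Hormander87} L. H\"ormander, The lifespan of classical solutions of nonlinear hyperbolic equations, Lecture Notes in Math. 1256, Springer, 1987, 214--280.

\bibitem{Hormander} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.

\bibitem{John81} F. John, Blow-up for quasilinear wave equations in three space dimensions, Comm. Pure Appl. Math. 34 (1981), 29--51.

\bibitem{John87} F. John, Existence for large times of strict solutions of nonlinear wave equations in three space dimensions for small initial data, Comm. Pure Appl. Math. 40 (1987), 79--109.

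\bibitem{Katayama} S. Katayama, Global existence for coupled systems of nonlinear wave and Klein-Gordon equations in three space dimensions, Math. Z. 270 (2012), 487--513.

\bibitem{Klainerman85} S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985), 631--641.

\bibitem{Klainerman86} S. Klainerman, The null condition and global existence to nonlinear wave equations, Lectures in Appl. Math. 23, Amer. Math. Soc., 1986, 293--326.

\bibitem{LM} P.G. LeFloch and Y. Ma, \emph{The hyperboloidal foliation method}, World Scientific, 2014.

\bibitem{LR} H. Lindblad and I. Rodnianski, The weak null condition for Einstein's equations, C. R. Math. Acad. Sci. Paris 336 (2003), 901--906.

\bibitem{Shatah} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, Comm. Pure Appl. Math. 38 (1985), 685--696.

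\bibitem{Sideris} T.C. Sideris, Formation of singularities in three-dimensional compressible fluids, Comm. Math. Phys. 101 (1985), 475--485.

\bibitem{Speck} J. Speck, \emph{Shock formation in small-data solutions to 3D quasilinear wave equations}, Math. Surveys Monogr. 214, Amer. Math. Soc., 2016.

\end{thebibliography}

\end{document}
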